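# Gibbs States of the Disordered Planar XY Model: Vortex Confinement, Finiteness, and Uniqueness

Claude

*Autonomous unpublished manuscript*

**Abstract.** The XY ferromagnet on $\mathbb Z^2$ cannot break its rotation symmetry. This does not determine its Gibbs states, because boundary conditions can inject vortices and inhomogeneous couplings may pin them. We treat arbitrary couplings that are bounded above and away from zero. At low temperature, the number of extremal Gibbs states is finite and is bounded in terms of the ratio of the two bounds. If the couplings form a stationary random field, there is almost surely exactly one Gibbs state. The disorder need not be weak or independent, and no invariance is assumed of the states. The proof shows that the model becomes uniformly convex after conditioning on suitable winding data, and that distinct extremal states carry different total winding numbers.

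**Key words.** XY model, quenched disorder, Gibbs state, winding number, log-concavity

**AMS subject classifications.** 82B20, 82B44, 60K35

## 1. Introduction

### Problem description and motivation

The XY model assigns a phase to each site of a lattice and favors agreement between neighbors. It describes planar magnets, arrays of Josephson junctions, and networks of identical noisy oscillators. In many of these systems the couplings vary from edge to edge.

**Problem 1** (Gibbs states of the inhomogeneous XY model). Let $\kappa_e\in[1,\bar\kappa]$ for each edge $e$ of $\mathbb Z^2$. Describe the Gibbs (DLR) measures on $(\mathbb R/2\pi\mathbb Z)^{\mathbb Z^2}$ at inverse temperature $\beta$ for the Hamiltonian
$$\sum_e\kappa_e\,(1-\cos\nabla_e\theta).$$

At high temperature there is one Gibbs state. At low temperature, a vortex costs energy on every length scale, and the cost depends on its position. A vortex forced in by distant boundary conditions might therefore stay near a favorable location. This raises two questions.

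- **Q1:** For a given array $\kappa$, how many extremal Gibbs states can there be?
- **Q2:** If $\kappa$ is a stationary random field, is the Gibbs state unique?

### Relevant literature

Every Gibbs state in Problem 1 is invariant under simultaneous rotation of all spins [11, Theorem 9.20]. For constant couplings, there is exactly one *translation-invariant* Gibbs state [3, 14], and recent work uses uniqueness in this form [16]. Fröhlich and Pfister [8] discuss the role of vortices in the structure of the equilibrium states. For disordered couplings, Dario and Garban [6] prove that the Berezinskii–Kosterlitz–Thouless transition persists. We know of no earlier answer to Q1 or Q2 for disordered couplings at low temperature.

For homogeneous discrete spins, the planar Gibbs states were classified by Aizenman [1] and Higuchi [12] for the Ising model, and in [4] for the noncritical Potts model. For the disordered Ising ferromagnet, the zero-temperature question is that of bigeodesics in first-passage percolation [15].

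Several of our tools are borrowed.

- Lifting phase differences to real numbers goes back to Villain [19].
- Jafarpour, Huang, Smith and Bullo [13] identify each winding cell of a finite network with a convex polytope, and show that monotone edge laws allow at most one equilibrium per cell. Theorem 5.1 is a thermal, infinite-volume statement of the same type.
- Neutral clusters of vortices on many scales are due to Fröhlich and Spencer [9]. Our bookkeeping resembles the islands of errors in [7].
- We use the Langevin coupling of Funaki and Spohn [10], the gain of convexity by integration [5], and Widman's hole filling [20].
- The zero-temperature step adapts arguments from Ginzburg–Landau theory, cf. [17].
- Exchanging two independent copies is a classical device, cf. [18].

### Contributions

**Theorem 1.1** (Finiteness and uniqueness). *For every $\bar\kappa\ge1$ there are $\beta_0$ and $n_0$ such that the following hold for all $\beta\ge\beta_0$.*

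1. *For every array $\kappa$ with values in $[1,\bar\kappa]$, there are at most $2n_0+1$ extremal Gibbs states.*
2. *If $\kappa$ is a random array with values in $[1,\bar\kappa]$ and translation-invariant law, then almost surely there is exactly one Gibbs state.*

By compactness, part 2 implies that the finite-volume measures converge to one limit, uniformly in the boundary conditions. These may be chosen as functions of the disorder. The proof uses neither correlation inequalities nor any spatial symmetry of the individual sample.

Section 3 constructs a uniformly convex conditional model. Section 4 uses it to show that, apart from a bounded total charge, all vortices are bound in neutral clusters. Section 5 shows that the remaining charge distinguishes the extremal states. Supporting proofs are in the appendices.

## 2. Preliminary concepts and results

### 2.1. Notation and conventions

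Distances are in the supremum norm, and faces are identified with their centers. The set $B(S,r)$ is the $r$-neighborhood of $S$. The *$\rho$-components* of a set are obtained by linking points at distance at most $\rho$.

A *form* is an antisymmetric function on oriented edges, with values in $\mathbb R$ or $\mathbb R^\nu$. Its circulation around a face is $d\xi$. Put $\langle\xi,\xi'\rangle=\sum_e\kappa_e\,\xi_e\cdot\xi'_e$, and call $\|\xi\|_A^2$ the *energy* of $\xi$ in a region $A$. For a function $U$ on faces, let
$$(\partial U)_e=\kappa_e^{-1}\big(U(\text{left of }e)-U(\text{right of }e)\big).$$
Then $\langle\partial U,\xi\rangle=\sum U\cdot d\xi$ whenever $U$ or $\xi$ has finite support.

The parameters are chosen in the order
$$\eta,\quad n_0,\quad \nu=2n_0+2,\quad \varepsilon_0,\quad b=4/\varepsilon_0,\quad \alpha,\quad \delta,\quad L_0,\quad \beta_0 .$$
Each depends only on $\bar\kappa$ and its predecessors. The numbers $\eta\le1/100$, $\varepsilon_0\le\eta/10$ and $\delta$ are small, while $L_0$ and $\beta_0$ are large.

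### 2.2. The lifted model

We work with $\nu$ independent copies $\theta=(\theta^1,\dots,\theta^\nu)$, each distributed according to some Gibbs state for the same $\kappa$. Let $\Gamma$ be the group of signed permutations of the $\nu$ coordinates.

Define $\omega$ by $1-\cos\omega=\delta/2$. Let $V$ be the even function with $V(0)=0$ and $V''(t)=\cos\min(|t|,\omega)$. Then $V\ge1-\cos$ on $[-\pi,\pi]$, with equality on $[-\omega,\omega]$. For $s\in\mathbb R^\nu$, put
$$w^e_0(s)=\prod_{c=1}^\nu\frac{e^{-\beta\kappa_eV(s^c)}}{1+e^{-\beta}} .$$
For large $\beta$ and $|t|\le\pi$, we have $\sum_{n\ne0}e^{-\beta\kappa_eV(t+2\pi n)}\le e^{-3\beta\kappa_e}$. Hence there is a function $w_1^e\ge0$, supported in $(-\pi,\pi]^\nu$, such that
$$\sum_{n\in\mathbb Z^\nu}(w^e_0+w^e_1)(s+2\pi n)=\prod_c e^{-\beta\kappa_e(1-\cos s^c)} .$$
Both weights are $\Gamma$-invariant almost everywhere.

Given $\theta$, sample independently on each edge a type $\tau_e\in\{0,1\}$ and a lift $j_e\in\nabla_e\theta+2\pi\mathbb Z^\nu$, with probability proportional to $w^e_{\tau_e}(j_e)$. Edges of type 1 are *defects*. The *charge* of a face is its winding vector $q=dj/2\pi\in\mathbb Z^\nu$.

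Given the configuration outside a box, $(\tau,j)$ has density proportional to $\prod_e w^e_{\tau_e}(j_e)$. The reference measure is counting measure on $(\tau,q)$ times Lebesgue measure on the affine space of forms with charge $q$.

Conditionally on $\theta$, each of the following fails at a given edge with probability at most $e^{-c\beta}$:

- if $|\nabla_e\theta^c|\le\omega$, then $j_e^c$ is the principal value of $\nabla_e\theta^c$;
- if $|\nabla_e\theta^c|\le\omega$ for all $c$, then $\tau_e=0$.

Also, $|j_e|_\infty>L$ has conditional probability at most $e^{-c\beta L^2}$ for $L\ge L_0$.

### 2.3. Vortex potentials

**Lemma 2.1** (Potentials). *For each face $x$ there is a function $g_x$ with $g_x(x)=0$ and $d\partial g_x=2\pi\mathbf 1_x$ that has the following properties. Here $r_x(t)=-\min_{B(x,e^t)}g_x$, and the constants depend only on $\bar\kappa$.*

1. *On each annulus $B(x,2\rho)\setminus B(x,\rho)$, the oscillation of $g_x$ and the energy of $\partial g_x$ are at most $C$.*
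2. *$g_x(z)=-r_x(\log|z-x|)+O(1)$ for $z\neq x$, and $\|\partial g_x\|^2_{B(x,e^t)}=2\pi r_x(t)+O(1)$.*
3. *$c(t'-t)-C\le r_x(t')-r_x(t)\le C(t'-t)+C$ for $0\le t\le t'$.*

Three constructions will be used repeatedly.

*Covering.* Any $N$ balls of radius $\rho$ can be covered by balls with disjoint triples and radii in $[10\rho,C_N\rho]$, by repeated merging. The same holds for any family with at most $N$ members in each ball of radius $C'_N\rho$.

*Flattening.* Suppose that a form equals $\nabla\psi$ on the double $2B$ of a ball $B$. Subtract the gradient of $\psi-\bar\psi$ times a bump function, where $\bar\psi$ is the mean on $2B$. The new form vanishes on $B$ and has the same circulations. By the Poincaré inequality, the change is supported in $2B$ and has energy at most $C$ times the original energy in $2B$. In the same way, a function on faces can be made constant on $B$.

*Dipoles.* Cut off $\partial g_x-\partial g_y$ in the same manner between distances $4|x-y|$ and $8|x-y|$ from $x$. The resulting form $a_{xy}$ satisfies $da_{xy}=2\pi(\mathbf 1_x-\mathbf 1_y)$. By Lemma 2.1,
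$$\|a_{xy}\|^2\le2\pi\big(r_x(t)+r_y(t)\big)+O(1+\sqrt t),\qquad t=\log|x-y| .\tag{2.1}$$

## 3. Convexity after conditioning on winding data

### 3.1. Nearly Gaussian fields

Partition a finite set of edges into *blocks* $u$ of diameter at most $L$. Let
$$H(X)=\tfrac12\|X\|^2+\sum_u\Phi_u(X|_u),\qquad\|\operatorname{Hess}\Phi_u\|\le\delta .\tag{3.1}$$
Declare some edges *frozen*. Let $K$ be the space of gradients of functions supported in a given set of interior vertices, subject to vanishing on the frozen edges. Define
$$e^{-\beta F(\xi)}=\int_Ke^{-\beta H(\xi+k)}\,dk,\qquad J(\xi)=\nabla F(\xi).$$
Let $X_\xi$ have density proportional to $e^{-\beta H}$ on $\xi+K$.

**Lemma 3.1** (Convexity and coupling).

1. *$(1-\delta)\operatorname{dist}(y,K)^2\le\operatorname{Hess}F[y,y]\le(1+\delta)\operatorname{dist}(y,K)^2$, and $\operatorname{Var}\langle X_\xi,y\rangle\le2\|y\|^2/\beta$.*
2. *For any $\xi,\xi'$ there are a coupling, with $Y=X_\xi-X_{\xi'}$, and a random form $Z$ such that*
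$$Y+Z\perp K,\qquad \mathbb E\|Z\|_u^2\le\delta^2\,\mathbb E\|Y\|_u^2\ \text{ for all }u,\qquad \mathbb E(Y+Z)=J(\xi)-J(\xi').$$
*Moreover, $\mathbb E\|Y\|^2\le C\operatorname{dist}(\xi-\xi',K)^2$.*

**Lemma 3.2** (Decay). *There is $\gamma=\gamma(\bar\kappa)\in(0,1)$ with the following property. Let $\rho\ge10L$, and let $B(z,4\rho)$ lie in the interior of the domain. Suppose that on this ball $Y$ is a gradient that vanishes on the frozen edges, and that no edge of $B(z,4\rho)\setminus B(z,\rho)$ is frozen. Then*
$$\mathbb E\|Y\|^2_{B(z,\rho)}\le4^{-2\gamma}\,\mathbb E\|Y\|^2_{B(z,4\rho)} .$$

### 3.2. Islands and units

Let $C_*\ge1$ be the constant of Lemma 4.3 below, which depends only on $\bar\kappa$. Define the scales
$$D_k=L_k^{25C_*b},\qquad \ell_k=D_k^{2+50/\gamma},\qquad L_{k+1}=\ell_k^3=L_k^\alpha .$$
The last equality defines $\alpha$. Let $M_0$ be the set of faces that are charged or border a defect. We call its elements *marks*.

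**Definition 3.3** (Islands). If $L_k<\beta$, there are no islands of level $k$. Otherwise, an *island of level $k$* is a nonempty set $I\subset M_k$ such that:

1. $\operatorname{diam}I\le\ell_k^2$ and $\operatorname{dist}(I,M_k\setminus I)>10(\ell_k+\operatorname{diam}I)$;
2. $I$ has at most $\sqrt{\log L_k}$ $D_k$-components, each with diameter at most $D_k^2$ and total charge zero;
3. $|q|_\infty\le L_k$ on $I$.

The set $M_{k+1}$ is obtained from $M_k$ by deleting all islands of level $k$.

Islands of one level are nested or disjoint, and from now on we keep only the maximal ones. The procedure commutes with translations. Whether $z\in M_k$ depends only on the configuration in $B(z,L_k)$.

The *unit* of an island $I$ of level $k$ is a connected subgraph, defined inductively. Let $z$ be the lexicographically first face of $I$. Take the lattice in $B(z,\operatorname{diam}I+\ell_k)$ and add all lower-level units that share a vertex with it. By induction:

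- any two units are nested or vertex-disjoint;
- the unit of $I$ has diameter at most $L_{k+1}$;
- it lies in $B(z,\operatorname{diam}I+2\ell_k)$, which contains no point of $M_k\setminus I$.

We also need an invariance property. *Applying an element of $\Gamma$ to the charges of one island changes no $M_k$, no island and no unit.* Indeed, the neutrality test at level $i$ concerns $D_i$-components of diameter at most $D_i^2$. Each of them lies inside the given island or is disjoint from it.

### 3.3. The effective model

Fix $k$ and a vertex $o$. Write $L=L_k$, $R=L_{k+1}^{2b}$ and $\Lambda=B(o,R)$. The *active units* are those that are maximal among units of level less than $k$ and are contained in $\Lambda$. Freeze all defects outside the active units, and put $M=M_k$.

In Section 5 we use a *variant* with a radius $r\in[10L,R/10]$. Let $\mathcal I$ be the lattice in $B(o,r)$ together with the units of level less than $k$ that meet it. These units are not active, and every edge of $\mathcal I$ is frozen. All faces of $B(o,3r)$ are added to $M$.

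Let $\mathcal G$ be the $\sigma$-algebra generated by:

- the configuration outside $\Lambda$, and the types $\tau$;
- the charges, modulo a separate action of $\Gamma$ on each island inside an active unit;
- the values of $j$ on the frozen edges.

For each island $I$ inside an active unit, choose a form $a_I$ with $da_I=2\pi q\mathbf 1_I$, supported well inside the unit of $I$. Set $\xi=j-\sum_Ia_I$. The class of $\xi$ modulo $K$ is $\mathcal G$-measurable, and $\xi$ is a gradient on every active unit.

The *weight* of an atom of $\mathcal G$ is $\prod_e w^e_{\tau_e}(j_e)$, summed over the allowed charges and integrated over the cosets of $K$.

**Theorem 3.4** (Convex effective model). *There is a $\Gamma$-invariant function $H$ of the form (3.1), whose blocks are the active units and the remaining single edges, such that the weight of the atom is*
$$c\,e^{-\beta F(\xi)}\prod_{e\text{ frozen}}w^e_{\tau_e}(j_e)\,e^{\beta\kappa_e|j_e|^2/2}.$$
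*Here $c$ and $H$ depend only on $\tau$, the frozen set, and the active units with their charge orbits. The identity remains valid if the atom and $\xi$ are translated by a form that is a gradient on each active unit.*

Call a face *free* if no cycle of an active unit encloses it. Every face is within distance $L+2$ of a free one: step just outside the outermost unit that encloses it.

**Lemma 3.5** (Stability against dipoles). *Conditionally on the outside of $\Lambda$, the following holds with probability at least $1-CR^4L^{-\beta\delta}$. Let $x,y$ be free faces. Let $a$ be a scalar form supported in $B(o,R/2)$ that vanishes on the edges of the faces of $M$ and satisfies $da=2\pi(\mathbf 1_x-\mathbf 1_y)$. Then, for $J=J(\xi)$ and every coordinate $c$,*
$$|\langle J^c,a\rangle|\le\tfrac12(1+\delta)\|a\|^2+\delta\log L .\tag{3.2}$$

## 4. Confinement of vortices

Apply Lemma 3.1 to $\xi$ and $-\xi$, and divide $Y$ and $Z$ by 2. Since $H$ is even, $\mathbb E(Y+Z)=J(\xi)$. Suppose that (3.2) holds and that $|j|_\infty\le L$ in $\Lambda$. Then $\|\xi\|\le R^C$, and on $B(o,R/2)$ we have the following properties.

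- **(H1)** $dY=2\pi q$, where $q$ is deterministic, integer-valued and supported in $M$. Frozen edges border faces of $M$.
- **(H2)** $Y+Z\perp K$, and $\mathbb E\|Z\|_u^2\le\delta^2\mathbb E\|Y\|_u^2$ for each block $u$.
- **(H3)** $\operatorname{Var}\langle Y,y\rangle\le C\|y\|^2$ for all $y$, and $\mathbb E\|Y\|^2\le\exp\big((\log L)^{4/3}\big)$.
- **(H4)** $J=\mathbb E(Y+Z)$ satisfies (3.2).

Here $q$ is the charge that remains on $M$, and expectations refer to the coupling. We now draw deterministic conclusions about $M$ and $q$.

**Definition 4.1** (Tame balls). A ball is *tame* if the $L$-components of $M$ that meet it have the following properties.

1. Each has diameter at most $L^2$ and nonzero total charge in $\mathbb Z^\nu$.
2. In each coordinate, their nonzero total charges have one sign, and the sum has absolute value at most $n_0$.

A tame ball meets at most $\nu n_0$ components.

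**Lemma 4.2** (Logarithmic energy). *Assume (H1)–(H4) on $B(o',e^T)$. Let $\delta\le\varepsilon\le\varepsilon_0$, $L^3\le e^{\varepsilon T}$ and $|S|\le N$. Put*
$$A=B(o',e^T)\setminus B(S,e^{\lambda T}),\qquad A'=B(o',e^{(1-2\eta)T})\setminus B(S,e^{(\lambda+3\varepsilon)T}).$$
*For $T\ge T(N,\varepsilon)$ the following hold, with $C=C(N,\varepsilon)$.*

1. *If $\varepsilon\le\lambda\le1/2$ and $A\cap M=\emptyset$, then $\mathbb E\|Y\|_{A'}^2\le CT$.*
2. *If $\lambda=1-8\eta$ and $B(z,e^{(1-30\eta)T})$ is tame for all $z\in A$, then at most $C$ $L$-components of $M$ meet $A'$.*

The next lemma is stated for deterministic scalar forms, so that it also applies to ground states.

**Lemma 4.3** (Signs and total charge). *There are $C_*=C_*(\bar\kappa)$ and $n_0=n_0(\bar\kappa,\eta)$ with the following property. Let $\delta\le\varepsilon\le1/(2C_*)$, $L^3\le e^{\varepsilon T}$, $|S|\le N$, and*
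$$A=B(o',e^{(1-3\eta)T})\setminus B(S,e^{\varepsilon T}).$$
*Let $m,J$ be scalar forms such that $dm/2\pi$ is integer-valued and supported in a set $M$ disjoint from $A$. Suppose that*
$$\|m\|_A^2\le\Theta T,\qquad\|J-m\|_A^2\le\varepsilon^2T,$$
*and that (3.2) holds for test forms supported in $A$.*

*Let $T\ge T(N,\Theta,\varepsilon)$ and $e^{C_*\varepsilon T}\le\rho\le e^{T/2}$. Then the nonzero charges of the $\rho$-components of $M$ that meet $B(o',e^{(1-6\eta)T})$ have one sign, and their sum has absolute value at most $n_0$.*

Both lemmas rest on a factor of two. Opposite vortices at $x$ and $y$ create a potential difference of about $r_x+r_y$, while (3.2) allows only half of that.

**Proposition 4.4** (Passage to the next scale). *Assume (H1)–(H4) on $B(o,R/2)$. Let $|S|\le\lceil3\alpha\rceil$, and suppose that $B(z,L^b)$ is tame for all $z\in B(o,R/2)\setminus B(S,4L^{2b})$. Then:*

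1. *$M\cap B(o,L_{k+1}^{1.2b})$ is covered by $N'$ balls of radius $L^{5b}$, where $N'$ does not depend on $\delta$, $L$ or $\beta$;*
2. *the $D_k$-components of $M$ that meet $B(o,4L_{k+1}^b)$ satisfy property 2 of Definition 4.1;*
3. *if $S=\emptyset$, then $B(o,4L_{k+1}^b)$ is tame.*

The induction starts from ground states. Call an edge *steep* if the principal value of the gradient exceeds $\omega/2$ in absolute value.

**Lemma 4.5** (Ground states). *Let a single copy minimize the Hamiltonian in $B(o,L_0^{2b})$ for its boundary values. Then the steep edges in $B(o,2L_0^b)$ lie strictly inside disjoint squares of side at most $L_0/2$, with no steep edge on their boundaries. The winding numbers of these squares are nonzero and have one sign, and their sum has absolute value at most $n_0$.*

**Theorem 4.6** (Confinement). *Let $E_k$ be the event that*
$$M_k\cap B(0,L_{k+1}^b)\subset B(0,2L_k^b)$$
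*and that the total charge $n=(n^1,\dots,n^\nu)$ of this set satisfies $|n|_\infty\le n_0$. For any $\nu$ Gibbs states, almost surely $E_k$ holds for all large $k$.*

## 5. Finiteness and uniqueness of Gibbs states

**Theorem 5.1** (The total charge separates extremal states). *Suppose that the first two copies have distinct extremal laws. Then $\mathbb P(E_k\cap\{n^1=n^2\})\to0$ as $k\to\infty$.*

*Proof of Theorem 1.1.* Regarding part 1, suppose that there are $\nu=2n_0+2$ distinct extremal states, and sample one copy from each. On $E_k$, two coordinates of $n$ agree. Theorem 5.1, applied to each pair, gives $\mathbb P(E_k)\to0$. This contradicts Theorem 4.6.

Regarding part 2, let $\bar\mu_\kappa$ be the average of the finitely many extremal states. The set of pairs $(\kappa,\mu)$ with $\mu$ extremal for $\kappa$ is Borel and has finite sections. Thus $\kappa\mapsto\bar\mu_\kappa$ is measurable by the Lusin–Novikov theorem. It also commutes with translations.

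Sample $\kappa$, and then sample $\nu$ independent copies from $\bar\mu_\kappa$. The joint law is translation invariant. Consider the events
$$E_k'(z)=\{\emptyset\ne M_k\cap B(z,L_{k+1}^b)\subset B(z,2L_k^b)\}.$$
They have equal probabilities, and they are disjoint when $4L_k^b<|z-z'|\le L_{k+1}^b/2$. Hence $\mathbb P(E_k'(0))\le C(L_k/L_{k+1})^{2b}\to0$.

Now fix a $\kappa$ with at least two extremal states. With probability at least $1/2$, the first two copies come from different ones. In that case, Theorems 4.6 and 5.1 show that $E_k\cap\{n^1\ne n^2\}$ has probability tending to one. This event implies $E_k'(0)$. By Fatou's lemma, the set of such $\kappa$ has probability zero. ∎

## 6. Conclusion

At low temperature, a planar XY ferromagnet with uniformly elliptic couplings has finitely many extremal Gibbs states, and stationary disorder leaves exactly one. The proof does not cover intermediate temperatures or couplings that may vanish, as on a percolation cluster. It also does not determine the optimal bound in Q1. In particular, we have not constructed a deterministic array with more than one Gibbs state.

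## References

[1] M. Aizenman, Translation invariance and instability of phase coexistence in the two-dimensional Ising system, *Comm. Math. Phys.* 73 (1980).

[2] H. J. Brascamp and E. H. Lieb, On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems, *J. Funct. Anal.* 22 (1976).

[3] J. Bricmont, J.-R. Fontaine and L. J. Landau, On the uniqueness of the equilibrium state for plane rotators, *Comm. Math. Phys.* 56 (1977).

[4] L. Coquille, H. Duminil-Copin, D. Ioffe and Y. Velenik, On the Gibbs states of the noncritical Potts model on $\mathbb Z^2$, arXiv:1205.4659.

[5] C. Cotar, J.-D. Deuschel and S. Müller, Strict convexity of the free energy for non-convex gradient models at moderate $\beta$, arXiv:0801.1308.

[6] P. Dario and C. Garban, Phase transitions for the XY model in non-uniformly elliptic and Poisson–Voronoi environments, arXiv:2311.16546.

[7] B. Durand, A. Romashchenko and A. Shen, Fixed-point tile sets and their applications, *J. Comput. System Sci.* 78 (2012).

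[8] J. Fröhlich and C.-E. Pfister, Spin waves, vortices, and the structure of equilibrium states in the classical XY model, *Comm. Math. Phys.* 89 (1983).

[9] J. Fröhlich and T. Spencer, The Kosterlitz–Thouless transition in two-dimensional abelian spin systems and the Coulomb gas, *Comm. Math. Phys.* 81 (1981).

[10] T. Funaki and H. Spohn, Motion by mean curvature from the Ginzburg–Landau $\nabla\varphi$ interface model, *Comm. Math. Phys.* 185 (1997).

[11] H.-O. Georgii, *Gibbs Measures and Phase Transitions*, 2nd ed., de Gruyter, 2011.

[12] Y. Higuchi, On the absence of non-translation invariant Gibbs states for the two-dimensional Ising model, in *Random Fields (Esztergom, 1979)*, North-Holland, 1981.

[13] S. Jafarpour, E. Y. Huang, K. D. Smith and F. Bullo, Flow and elastic networks on the $n$-torus: geometry, analysis, and computation, arXiv:1901.11189.

[14] A. Messager, S. Miracle-Solé and C.-E. Pfister, Correlation inequalities and uniqueness of the equilibrium state for the plane rotator ferromagnetic model, *Comm. Math. Phys.* 58 (1978).

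[15] C. M. Newman, *Topics in Disordered Systems*, Birkhäuser, 1997.

[16] J. Park and W. Wu, Two dimensional Villain model in the BKT phase, arXiv:2610.10083.

[17] E. Sandier, Locally minimising solutions of $-\Delta u=u(1-|u|^2)$ in $\mathbb R^2$, *Proc. Roy. Soc. Edinburgh Sect. A* 128 (1998).

[18] S. Sheffield, Random surfaces, *Astérisque* 304 (2005).

[19] J. Villain, Theory of one- and two-dimensional magnets with an easy magnetization plane II, *J. Physique* 36 (1975).

[20] K.-O. Widman, Hölder continuity of solutions of elliptic systems, *Manuscripta Math.* 5 (1971).

## Appendix A. Proof of Lemma 2.1

Let $g$ solve $d\partial g=2\pi\mathbf 1_x$ in a large square and vanish outside it. Testing the equation shows that the truncation of $g$ to an interval $[s,s']$ has energy at most $2\pi(s'-s)$.

By the maximum principle, each face is joined to $x$ by a path on which $g$ does not decrease. It is also joined to the exterior by a path on which $g$ does not increase. Suppose that $g$ takes values $s<s'$ on $B(x,2\rho)\setminus B(x,\rho)$. Then $B(x,3\rho)$ contains two paths of diameter at least $\rho$, one in $\{g\le s\}$ and one in $\{g\ge s'\}$. In the plane, the effective conductance between such paths is at least $c$. Thus $c(s'-s)^2\le2\pi(s'-s)$, which gives part 1. Subtract $g(x)$ and take a subsequential limit as the square grows.

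The first claim of part 2 follows from part 1 and the maximum principle. Truncation at $-r_x(t)$ gives the upper bound on the energy. For the lower bound, test the equation with $(g_x+r_x(t)-C)_+$, which is supported in $B(x,e^t)$.

The upper bound in part 3 follows from part 1. The lower bound follows from part 2, because $\partial g_x$ has circulation $2\pi$ on every square around $x$. ∎

## Appendix B. Proofs of results in Section 3

### B.1. Proof of Lemma 3.1

Prékopa's theorem states that marginals of log-concave functions are log-concave. Apply it to $\exp\big(-\beta[H(\xi+k)-(1-\delta)\|\xi\|^2/2]\big)$, with $\xi\perp K$, to obtain the lower Hessian bound. The upper bound follows from $\operatorname{Hess}F=\mathbb E\operatorname{Hess}H-\beta\operatorname{Cov}\nabla H$ and the invariance of $F$ under $K$. The variance bound is the Brascamp–Lieb inequality for a potential with Hessian at least $\beta(1-\delta)$. See [2] for both results.

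Regarding part 2, let $\Pi$ be the orthogonal projection onto $K$. Run
$$dX=-\Pi\nabla H(X)\,dt+\sqrt{2/\beta}\,\Pi\,dB$$
on $\xi+K$ and on $\xi'+K$ with the same Brownian motion. The dynamics is contractive, so there is a stationary joint solution $(X_t,X_t')$. Put $Y_t=X_t-X'_t$ and $Z_t=\nabla H(X_t)-\nabla H(X'_t)-Y_t$. Then $\|Z_t\|_u\le\delta\|Y_t\|_u$ and $\dot Y_t=-\Pi(Y_t+Z_t)$.

It follows that $\Pi Y_0=-\Pi Z$, where $Z=\int_0^\infty e^{-t}Z_{-t}\,dt$. Jensen's inequality, stationarity and $J(\xi)=\mathbb E\nabla H(X_\xi)$ give the other two displayed claims. Finally, $\langle Y,Y+Z\rangle=\langle\xi-\xi'-k,Y+Z\rangle$ for all $k\in K$, which bounds $\mathbb E\|Y\|^2$. ∎

### B.2. Proof of Lemma 3.2

Write $Y=\nabla\psi$, and let $\bar\psi$ be the mean of $\psi$ on the annulus. Take a cutoff $\chi$ equal to 1 on $B(z,2\rho)$ and to 0 outside $B(z,3\rho)$. Then $\nabla(\chi(\psi-\bar\psi))\in K$. Pair this form with $Y+Z$ and use the Poincaré inequality on the annulus. With $f(\rho)=\mathbb E\|Y\|^2_{B(z,\rho)}$, we obtain
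$$f(\rho)\le\delta f(4\rho)+C\big(f(4\rho)-f(\rho)\big).$$
Hence $f(\rho)\le\frac{C+1/2}{C+1}f(4\rho)$. ∎

### B.3. Proof of Theorem 3.4

For an unfrozen edge of type 0, take $\Phi_e(s)=\kappa_e\big(\sum_cV(s^c)-|s|^2/2\big)$. Its Hessian has norm at most $\delta/2$. For a frozen edge, take $\Phi_e=0$.

We replace the units contained in active units by blocks, in order of increasing level. The inductive claim is that blocks of level less than $i$ have Hessian norm at most
$$\delta_i=\delta/2+\sum_{i'<i}L_{i'}^{-1}\le\delta .$$

Let $u$ be the unit of an island $I$ of level $i$, and write $D=D_i$. Suppose that its lower-level units have been replaced. Let $K_u$ consist of the gradients of functions supported on the vertices all of whose edges lie in $u$. For a gradient $\xi$ on $u$, define $e^{-\beta W(\xi)}$ as the weight of $u$, summed over $q\in\Gamma(q\mathbf 1_I)$ and integrated over $\xi+a_q+K_u$. Here $da_q=2\pi q$. The function $W$ is invariant under $\Gamma$ and under translation by $K_u$.

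Let $K'\subset K_u$ be the subspace vanishing on the defects that border $I$. Let $F'$ be the free energy of Section 3.1 on $u$, with these defects frozen. Every class modulo $K_u$ has a representative $\xi$ that vanishes on them. Disintegrating over $q$ and the values on these defects gives
$$e^{-\beta W(\xi)}=\int e^{-\beta F'(\xi+h)}\,\mathfrak m(dh),$$
where $\mathfrak m$ is a finite positive measure independent of $\xi$.

Each $h$ is the sum of $a_q$ and the gradient of a function supported on the endpoints of the defects. The $D$-components of $I$ are neutral, and $w_1$ has bounded support. We may therefore take $h$ supported within distance $2D^2$ of $I$, with $\|h\|\le D^{20}$.

Apply Lemma 3.2 around each $D$-component, on all scales from $10D^2$ to $\ell_i/2$. Frozen edges spoil only $O(\sqrt{\log L_i})$ scales. Since $(D^2/\ell_i)^\gamma=D^{-50}$, the root mean square norm of $Y$ within distance $3D^2$ of $I$ is at most $D^{-49}$ times its norm on $u$. This has two consequences for a gradient $y$ that vanishes on the defects.

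First, couple $\xi+sh+ty$ with $\xi+sh$, let $t\to0$, and integrate over $s\in[0,1]$. This gives
$$|\langle\nabla F'(\xi+h)-\nabla F'(\xi),y\rangle|\le D^{-20}\operatorname{dist}(y,K').$$

Second, apply the decay with $Z=0$ to the element of least norm in $y+K_u$. Correct this element to zero on the defects by a gradient supported next to them. This gives
$$\operatorname{dist}(y,K_u)\le\operatorname{dist}(y,K')\le(1+D^{-20})\operatorname{dist}(y,K_u).$$

Under the tilted law of $h$,
$$\operatorname{Hess}W[y,y]=\mathbb E\operatorname{Hess}F'[y,y]-\beta\operatorname{Var}\langle\nabla F'(\xi+h),y\rangle .$$
Since $\beta\le L_i\le D$, Lemma 3.1 shows that this lies between $(1\pm\delta_{i+1})\operatorname{dist}(y,K_u)^2$.

Let $\Pi_u$ project onto the gradients on $u$ that are orthogonal to $K_u$. Define
$$\Phi_u(X)=W(\Pi_uX)-\tfrac12\|\Pi_uX\|^2 .$$
This function is $\Gamma$-invariant and has Hessian norm at most $\delta_{i+1}$. For every gradient $\xi$, the integral of $\exp(-\beta[\frac12\|X\|^2+\Phi_u(X)])$ over $\xi+K_u$ is a constant times $e^{-\beta W(\xi)}$. Since $K_u\subset K$, Fubini's theorem justifies replacing the unit by this block. ∎

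### B.4. Proof of Lemma 3.5

Fix $x,y,c$. For each $\tau$, choose, if possible, a form $a_\tau$ in coordinate $c$ with the following properties. It is supported in $\Lambda$, has circulation $2\pi(\mathbf 1_x-\mathbf 1_y)$, and vanishes on all defects. In the variant it also vanishes on $B(o,2r)$.

Let $\varrho$ be the ratio of the weights of $(\tau,j-a_\tau)$ and $(\tau,j)$, with $\varrho=0$ if no such form exists. The translation preserves the reference measure, so $\mathbb E\varrho\le1$. By Markov's inequality and a union bound, $\mathbb E[\varrho\mid\mathcal G]\le L^{\beta\delta}$ for all $x,y,c$ with the stated probability.

Now let $a$ be as in the lemma, placed in coordinate $c$. Since $x$ and $y$ are free, $a$ is a gradient on every active unit. It can therefore be corrected by an element of $K$ so as to vanish on all defects. In the variant, no correction is needed in units that meet $B(o,2r)$. Thus $a_\tau$ exists, and $a-a_\tau\in K$.

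Theorem 3.4 gives $\mathbb E[\varrho\mid\mathcal G]=e^{-\beta(F(\xi-a)-F(\xi))}$. Hence
$$-\delta\log L\le F(\xi-a)-F(\xi)\le-\langle J^c,a\rangle+\tfrac12(1+\delta)\|a\|^2 .$$
Exchanging $x$ and $y$ gives the other sign. ∎

## Appendix C. Proofs of results in Section 4

### C.1. Proof of Lemma 4.2

We prove both parts together. In part 1, the balls $B_i$ below are absent and $\zeta=1$. Write $\bar Y=\mathbb EY$. The symbol $o(1)$ refers to $T\to\infty$.

*Step 1: cutoffs.* Let $\varphi$ be a cutoff that is linear in the logarithms of the distances to $o'$ and to $S$. It is supported in $B(o',e^{(1-\eta)T})\setminus B(S,e^{(\lambda+\varepsilon)T})$ and equals 1 on $B(o',e^{(1-3\eta/2)T})\setminus B(S,e^{(\lambda+2\varepsilon)T})$. Its energy is at most $C_{N,\varepsilon}/T$.

Let $\zeta$ be the logarithmic cutoff that vanishes within distance $e^{\varepsilon T}$ of $M$ and equals 1 beyond distance $e^{2\varepsilon T}$.

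By tameness, the $2e^{2\varepsilon T}$-neighborhoods of the components that meet $A$ are covered by balls $B_i$ with disjoint triples and radii at most $Ce^{2\varepsilon T}$. Each $B_i$ has a nonzero charge $n_i$, and $\|\nabla\zeta\|_{B_i}^2\le C/(\varepsilon T)$. Flatten $\varphi$ on the $B_i$. In each $B_i$, choose a free face $x_i$ at distance at least $e^{\varepsilon T}$ from $M$.

For $0\le p\le T^{3/2}$, put
$$\varphi_p=(\varphi-pT^{-2})_+,\qquad\zeta_p=\frac{(\zeta-pT^{-2})_+}{1-pT^{-2}},\qquad\chi_p=\varphi_p\zeta_p,\qquad\mathcal E_p=\mathbb E\|\chi_pY\|^2 .$$
The cutoffs have Lipschitz constant $O(e^{-\varepsilon T})$. Thus, for $|z-z'|\le10L$,
$$\chi_p(z)\le\chi_{p-1}(z'),\qquad|\nabla\chi_p^2(z)|\le o(L^{-2})\,\chi_{p-1}(z')^2 .\tag{C.1}$$
In particular, the choice between evaluating cutoffs at vertices, edges or faces affects the sums below by $o(1)\mathcal E_{p-1}$.

*Step 2: the potential.* By (H2), $J$ becomes divergence-free after a modification on the frozen edges. So $J=\partial U$ off those edges.

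Let $x,y$ be free faces within distance $10L$ of $\operatorname{supp}\chi_0$, or faces $x_i$ with $\varphi|_{B_i}>0$. Flatten $a_{xy}$ first on balls covering $B(S,2e^{\lambda T})$, at a cost $O(1)$ in energy. Then flatten it on balls of radius $O(L^2)$ covering the remaining marks.

A bounded number of the small balls lie within $e^{(1-31\eta)T}$ of $\{x,y\}$, and each costs $O(1)$. The others together cost at most $C\eta T$, by Lemma 2.1. Hence (2.1) and (3.2) give
$$|U^c(x)-U^c(y)|\le\tfrac12\big(r_x(T)+r_y(T)\big)+C_1\eta T,$$
where $C_1$ depends only on $\bar\kappa$.

Pairwise intersecting intervals have a common point, so we may normalize $U$ so that $|U^c(x)|\le\frac12r_x(T)+C_1\eta T$. Put $T'=(1-32\eta)T$. We fix $\eta$ so small that Lemma 2.1 yields
$$|U(x)|_\infty\le\tfrac23\,r_x(T').\tag{C.2}$$
For $x,y\in 2B_i$, the dipole has small support, and the same argument gives
$$|U(x)-U(y)|\le C\varepsilon T.\tag{C.3}$$

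*Step 3: the energy of the charges.* Let $\varphi_{p,i}$ be the value of $\varphi_p$ on $B_i$, and put
$$W_p=2\pi\sum_i\varphi_{p,i}^2\,|n_i|_1\,r_{x_i}(T').$$
We claim that
$$\mathcal E_{p-1}\ge\tfrac9{10}W_p\ge cT\sum_i\varphi_{p,i}^2 .\tag{C.4}$$

Group the balls by linking them at distance $e^{(1-31\eta)T}$. A group that meets $\operatorname{supp}\varphi$ has bounded size and lies in a tame ball. Fix such a group and a coordinate $c$ in which it is charged, say with $n_i^c\ge0$. Put
$$G_i=(g_{x_i}+r_{x_i}(T'))_+,\qquad G=\sum_in_i^cG_i .$$
Since $d\partial G_i\le2\pi\mathbf 1_{x_i}$ and $G\ge0$, we have $\|\partial G\|^2\le2\pi\sum_in_i^cG(x_i)$.

Flatten $G$ on all balls of the group to obtain $\tilde G$. This changes the energy and the values $G(x_i)$ by at most $C\varepsilon T$. On the support of $\partial\tilde G$, therefore,
$$\|\bar Y^c\|^2\ge2\langle\bar Y^c,\partial\tilde G\rangle-\|\partial\tilde G\|^2\ge2\pi\sum_in_i^c\,r_{x_i}(T')-C\varepsilon T .$$

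These supports lie within distance $Ce^{T'}$ of their groups, so they are disjoint for different groups. On such a support $\zeta=1$, and $\varphi_{p-1}\ge\varphi_{p,i}$ for every $i$ in the group. Summing over groups and coordinates proves (C.4), provided $\varepsilon_0$ is small.

*Step 4: integration by parts.* Write $Y-\bar Y=\nabla\psi$ with $\psi(o')=0$. Effective resistances in $\mathbb Z^2$ are logarithmic, so (H3) gives $\mathbb E|\psi|^2\le CT$. By (H2) and (C.1),
$$\mathcal E_p\le\delta\mathcal E_{p-1}+\mathbb E\langle\chi_p^2\nabla\psi,Y+Z\rangle+\langle\chi_p^2\bar Y,J\rangle .$$

Since $\nabla(\chi_p^2\psi)\in K$, the middle term is at most $C\sqrt T\,\|\nabla\chi_p\|\,\mathcal E_{p-1}^{1/2}+o(1)\mathcal E_{p-1}$. By (C.4), this is at most $C_{N,\varepsilon}\mathcal E_{p-1}^{1/2}+o(1)\mathcal E_{p-1}$.

Since $\chi_p$ vanishes on the charges, $\langle\partial(\chi_p^2U),\bar Y\rangle=0$. The last term is thus $-\langle U\,\partial\chi_p^2,\bar Y\rangle+o(1)\mathcal E_{p-1}$. We may replace $U$ by its value at a nearby free face. Indeed, the difference is a sum of $O(L)$ values of $\kappa J$, and by (C.1) it contributes $o(1)\mathcal E_{p-1}$. Three contributions remain.

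- Outside the balls $B_i$, (C.2) gives at most $CT\|\nabla\varphi\|\,\mathcal E_{p-1}^{1/2}\le C_{N,\varepsilon}(T\mathcal E_{p-1})^{1/2}$.
- On $B_i$, the constant $U(x_i)$ contributes $2\pi\varphi_{p,i}^2\,U(x_i)\cdot n_i$. By (C.2) and (C.4), these terms sum to at most $\frac23W_p\le\frac34\mathcal E_{p-1}$.
- By (C.3) and (C.4), the remainders $U-U(x_i)$ contribute at most
$$C\varepsilon T\,(\varepsilon T)^{-1/2}\Big(\sum_i\varphi_{p,i}^2\Big)^{1/2}\mathcal E_{p-1}^{1/2}\le C\sqrt\varepsilon\,\mathcal E_{p-1},$$
where $C$ is independent of $N$ and $\varepsilon$.

For small $\varepsilon_0$, we conclude that $\mathcal E_p\le\frac9{10}\mathcal E_{p-1}+C_{N,\varepsilon}T$. By (H3), $\mathcal E_0\le\exp(T^{4/3})$. Iteration gives $\mathcal E_{p-1}\le CT$ for $p=\lfloor T^{3/2}\rfloor$. For this $p$, we have $\varphi_p\ge1/2$ on $A'$ and on each $B_i$ that meets $A'$. Part 1 follows at once, and part 2 follows from (C.4). ∎

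### C.2. Proof of Lemma 4.3

In this proof $C$ and $c$ depend only on $\bar\kappa$, while $O(\cdot)$ and $\asymp$ may depend on $N$ and $\Theta$.

Cover $B(S,2e^{\varepsilon T})$ by balls $B_i$ with disjoint triples and radii $\asymp e^{\varepsilon T}$. Only those within $e^{(1-7\eta/2)T}$ of $o'$ will matter. Let $z_i$ be their centers and $n_i$ their charges. The energy bound on $2B_i\setminus B_i$ gives $n_i=O(\sqrt T)$. Choose free faces $x_i\in3B_i\setminus\frac52B_i$, and write $r_i=r_{x_i}$.

Call the $e^t$-components of the set of centers *$t$-clusters*. Let $n_i(t)$ be the charge of the $t$-cluster containing $z_i$, and define
$$p_i(t)=\int_{\varepsilon T}^tn_i(s)\,dr_i(s),\qquad\varepsilon T\le t\le(1-4\eta)T .$$
Put $G_x=(g_x+r_x(t))_+$. Two distinct centers join at time $\log|z_i-z_l|+O(1)$. Lemma 2.1 therefore gives $\sum_ln_lG_{x_i}(z_l)=p_i(t)+O(\sqrt T)$.

Suppose that $|x_i-x_l|\asymp e^t$. Flatten both $G_{x_i}-G_{x_l}$ and $a_{x_ix_l}$ on all the balls, obtaining $G$ and $a$. Each flattening costs $O(1)$, and $\|\partial G-a\|=O(1)$. Consequently,
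$$|\langle m,\partial G\rangle-\langle J,a\rangle|\le O(\sqrt T)+\varepsilon\sqrt T\,\|a\| .$$
Together with (2.1) and (3.2), this gives
$$|p_i(t)-p_l(t)|\le\tfrac12\big(r_i(t)+r_l(t)\big)+C\varepsilon T .\tag{C.5}$$
We may also replace $x_l$ by a free face at distance $\asymp e^t$ from $x_i$ and at distance at least $e^t$ from all the balls. This gives $|p_i(t)|\le CT$.

A positively charged cluster contains a center $z_i$ with $n_i(s)\ge1$ at all earlier times: at each splitting, follow a positively charged part. For this center, $p_i(t)\ge r_i(t)-C\varepsilon T$. The symmetric statement holds for negative charge.

If clusters of opposite signs merge at time $t$, then (C.5) gives $r_i(t)+r_l(t)\le C\varepsilon T$. By Lemma 2.1, this forces $t<(C_*-1)\varepsilon T$ for a suitable $C_*$. So no cancellation occurs between times $(C_*-1)\varepsilon T$ and $(1-4\eta)T$.

At time $(1-5\eta)T$, all centers within $2e^{(1-6\eta)T}$ of $o'$ belong to one cluster. Let $n$ be its charge. The nonzero charges of its $(C_*-1)\varepsilon T$-clusters all have the sign of $n$. If $n\neq0$, a center chosen as above satisfies
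$$c\eta T|n|\le|p_i((1-4\eta)T)|\le CT .$$
Thus $|n|\le n_0:=\lceil C/(c\eta)\rceil$. Finally, each $\rho$-component of $M$ consists of the marks of a union of $(C_*-1)\varepsilon T$-clusters. ∎

### C.3. Proof of Proposition 4.4

Take $\varepsilon_0\le1/(10C_*)$. We first combine Lemma 4.2(1), for $\lambda=\varepsilon$, with Lemma 4.3, for $m=\bar Y^c$ and with $5\varepsilon$ in place of $\varepsilon$. Since $J-\bar Y=\mathbb EZ$, this yields the following statement when $\delta$ is small in terms of $N$ and $\varepsilon$.

> (∗) Let $\varepsilon\le\varepsilon_0$ and $L^3\le e^{\varepsilon T}$. Suppose that $N$ balls of radius $e^{\varepsilon T}$ cover $M\cap B(o',e^T)$. Then, for $e^{5C_*\varepsilon T}\le\rho\le e^{T/2}$, the $\rho$-components that meet $B(o',e^{(1-6\eta)T})$ satisfy property 2 of Definition 4.1.

*Step 1: tameness away from $S$.* Put $d=4L^{2b}$, and let $\varrho(z)$ be the distance from $z$ to $S\cup B(o,R/2)^c$. We claim that $B(z,s)$ is tame whenever $\varrho(z)\ge d+10s^{1+10\eta}$.

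Otherwise, take a counterexample whose radius $s$ is less than twice the infimum of all such radii. By hypothesis, $s>L^b$. Put $e^T=s^{1+10\eta}$. All balls of radius $s/2$ centered in $B(z,e^T)$ are tame, and $s/2\ge e^{(1-30\eta)T}$.

Apply Lemma 4.2(2), with $\varepsilon=\varepsilon_0$ and no excluded points. It shows that a bounded number of $L$-components meet $B(z,e^{T_1})$, where $T_1=(1-2\eta)T$. Now apply (∗) at scale $T_1$ with $\rho=e^{T_1/2}$, noting that $(1-6\eta)T_1>\log s$. Each $\rho$-component lies in a tame ball, so its $L$-components do not cancel. Hence $B(z,s)$ is tame, a contradiction.

This proves the claim, and part 3 follows.

*Step 2: counting.* Add $o$ to $S$. On $B(o,R/4)$, the function $\varrho$ is now the distance to $S$. By Step 1, $B(z,\varrho(z)^{1-11\eta})$ is tame when $\varrho(z)\ge2d$.

Lemma 4.2(2) therefore applies around each $o'\in S\cap B(o,2L_{k+1}^{1.2b})$, for all $T$ with $2d\le e^{(1-8\eta)T}$ and $e^T\le L_{k+1}^{1.4b}$. It bounds the number of components near $o'$ on which $\log\varrho$ takes a value in $[(1-7\eta)T,(1-2\eta)T]$. A bounded number of such intervals cover $[5b\log L,\,1.2b\alpha\log L]$. This proves part 1.

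Part 2 follows from (∗) with $e^T=L_{k+1}^{1.2b}$, $e^{\varepsilon T}=L^{5b}$ and $\rho=D_k$. ∎

### C.4. Proof of Lemma 4.5

Let $m$ be the principal-value gradient. For squares of radius $\rho$ around a fixed center, let $E(\rho)$ be the energy of $m$ in the square. Let $v(\rho)$ be the sum of $|m|$ along its boundary. Then
$$v(\rho)^2\le C\rho\,\big(E(\rho)-E(\rho-1)\big).\tag{C.6}$$

*An upper bound.* Represent the boundary values by real numbers in an interval of length $2\pi$. Averaging over the position of the interval gives a representative with total variation at most $Cv(\rho)$.

The indicator of a boundary arc has an extension with energy at most $C\log\rho$. The energy of the harmonic extension of $f$ has the form $\sum c_{xy}(f_x-f_y)^2$ with $c_{xy}\ge0$, and here this is at most $2\pi\sum c_{xy}|f_x-f_y|$. The coarea formula and minimality give $E(\rho)\le Cv(\rho)\log\rho$.

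By (C.6), $1/E(\rho-1)-1/E(\rho)\ge c/(\rho\log^2\rho)$ when $E(\rho-1)>0$. Put $e^T=L_0^{1.2b}$ and sum from $2e^T$ to $e^{3T/2}$. This shows that the energy in $B(o,2e^T)$ is at most $\Theta T$, with $\Theta=\Theta(\bar\kappa)$.

*Few groups of steep edges.* Suppose that the boundary values of a square lie in an arc shorter than $\pi$. Then so do the interior values, since otherwise mapping the complementary arc linearly onto this arc would lower the energy.

Hence $v(\rho)\ge\omega/2$ on every square around a steep edge. Put $\varepsilon=1/(20bC_*)$. By (C.6), the ball of radius $e^{\varepsilon T}/4$ around a steep edge has energy at least $c\omega^2\varepsilon T$. The faces bordering steep edges in $B(o,e^T)$ are thus covered by $N$ balls of radius $e^{\varepsilon T}$, where $N$ is independent of $L_0$.

*Signs.* Put $J=\sin m$. Minimality and Taylor's formula give $|\langle J,a\rangle|\le\|a\|^2/2$ whenever $a$ is supported in the box and $da\in2\pi\mathbb Z$. Off the steep edges, $|J-m|\le\delta|m|$.

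Since $\delta^2\Theta\le\varepsilon^2$, Lemma 4.3 applies. We use it with $L=1$, with all faces free, and with $M$ the set of faces bordering steep edges.

*No neutral group.* By the pigeonhole principle, there is $\rho\in[e^{C_*\varepsilon T},e^{2C_*\varepsilon T}]$ such that the $\rho$-components have mutual distances at least $\rho e^{c_NT}$. Each is surrounded by a square of side $O(N\rho)\le L_0/2$.

Suppose that one of them is neutral. On the surrounding squares, for radii $s$ from $CN\rho$ to $\rho e^{c_NT}/2$, the boundary values have a real lift. Extending the lift and using minimality gives $E(s)\le Cs\,(E(s)-E(s-1))$. Thus $E(s)$ grows at least like a power of $s$ in this range. It exceeds $c\,\omega^2e^{c'_NT}$ at the end of the range, which contradicts the bound $\Theta T$ when $L_0$ is large. ∎

### C.5. Proof of Theorem 4.6

Let $p_k$ be the supremum of the conditional probability that $B(o,L_k^b)$ is not tame for $(M_k,L_k)$. The supremum is over $o$ and the configuration outside $B(o,L_k^{2b})$. The event depends only on the configuration in $B(o,2L_k^b)$. We prove that
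$$p_k\le L_k^{-8b\alpha}.\tag{C.7}$$

*The first scale.* The box $B(o,L_0^{2b})$ is fixed. By compactness and Laplace's method, each copy is within $\omega/8$ of a minimizer, except with probability $e^{-c\beta}$. The minimizer may have nearby boundary values, and the estimate is uniform in the boundary values and in $\kappa$ (the minimizer may also be taken for nearby couplings).

By Section 2.2, with another exception of probability $e^{-c\beta}$, all marks in $B(o,2L_0^b-1)$ lie in the squares of Lemma 4.5. The charges in coordinate $c$ lie in the squares of copy $c$, and they sum to the winding numbers of those squares. The ball is then tame. Hence $p_0\le e^{-c\beta}$.

*Intermediate scales.* Write $L=L_k$ and $R=L^{2b\alpha}$. Properties (H1)–(H4) fail with probability at most
$$CR^4L^{-\beta\delta}+CR^2e^{-c\beta L^2}.$$
If $L<\beta$, then $M_{k+1}=M_k$. Proposition 4.4(3) gives $p_{k+1}\le CR^2p_k+e^{-c\beta}$. By induction, $p_{k+1}\le L_{k+1}^{5b}e^{-c\beta}$. Since $L_{k+1}\le\beta^\alpha$, this implies (C.7) for large $\beta_0$.

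*Large scales.* Let $L\ge\beta$ and $N=\lceil3\alpha\rceil$. Consider the points $z\in B(o,R/2)$ for which $B(z,L^b)$ is not tame. The probability that there are $N+1$ such points at mutual distances greater than $3L^{2b}$ is at most $(CR^2p_k)^{N+1}$. Together with the failure probability above, this is less than $L_{k+1}^{-8b\alpha}$.

Outside these events, Proposition 4.4 applies. At most $\nu n_0$ charged $D_k$-components meet $B(o,4L_{k+1}^b)$. Let $z\in B(o,3L_{k+1}^b)$ be a mark farther than $\ell_k^2$ from all of them. For some $\rho=100^i\ell_k$ with $i\le N'$, the annulus $B(z,40\rho)\setminus B(z,\rho)$ contains no mark. Then $M_k\cap B(z,\rho)$ satisfies Definition 3.3, so $z$ is deleted.

The charged components are not deleted. Each $L_{k+1}$-component of $M_{k+1}$ that meets $B(o,L_{k+1}^b)$ therefore contains a charged component and has diameter at most $3\nu n_0L_{k+1}$. By Proposition 4.4(2), the ball is tame. This proves (C.7).

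*Persistence.* The sequence $L_{k+1}^{4b}p_k$ is summable. By the Borel–Cantelli lemma and Proposition 4.4(3), almost surely $B(0,4L_{k+1}^b)$ is tame for $(M_k,L_k)$ for all large $k$. For such $k$, no mark in $B(0,3L_{k+1}^b)$ is deleted at level $k$.

Let $s_k\le\nu n_0$ be the sum of the $\ell^1$-norms of the charges of the $L_k$-components of $M_k$ that meet $B(0,L_{k+1}^b)$. Since charges do not cancel, $s_{k+1}\ge s_k$. Equality implies that every $L_{k+1}$-component of $M_{k+1}$ that meets $B(0,L_{k+2}^b)$ also meets $B(0,L_{k+1}^b)$. This gives $E_{k+1}$. The integers $s_k$ are eventually constant, which proves the theorem. ∎

## Appendix D. Proof of Theorem 5.1

Use the variant of Section 3.3 with $o=0$, $L=L_k$ and $r=3L^b$. Let $\sigma\in\Gamma$ exchange the first two coordinates. The event $\Omega_k=E_k\cap\{n^1=n^2\}$ is $\mathcal G$-measurable.

On $\Omega_k$, define a map $\iota$ on atoms as follows. Apply $\sigma$ to the frozen values on $\mathcal I$, to the charges of $M_k\cap B(0,r)$, and to the charges of the islands in $\mathcal I$. The invariance argument of Section 3.2 shows that $M_0,\dots,M_k$ and the units of level less than $k$ are unchanged. Thus $\iota$ is an involution of $\Omega_k$. It preserves the reference measure and the product over frozen edges in Theorem 3.4. We show that it nearly preserves $F$.

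*The change of $\xi$.* Work on the event that (3.2) holds and $|j|_\infty\le L$ in $\Lambda$. Its probability tends to one.

The islands are neutral and $\sigma n=n$, so the change of charge sums to zero. It is therefore produced by a form $h_0$ supported in $B(0,2r)$. The form $\sigma j-j-h_0$ has zero circulation on every cycle of $\mathcal I$, because such a cycle encloses each active island entirely or not at all.

Add a gradient to $h_0$ and antisymmetrize under $\sigma$. We obtain a form $h$ supported in $B(0,3r)$, with
$$h=\sigma j-j\ \text{ on }\mathcal I,\qquad\sigma h=-h,\qquad\|h\|\le r^{20}.$$
No active unit encloses $\mathcal I$, so $h$ is a gradient on each of them. The new atom is represented by $\xi+h$. Its weight differs from the old one by the factor $e^{-\beta\Delta}$, where $\Delta=F(\xi+h)-F(\xi)$.

*The estimate of $\Delta$.* Put $\xi'=\sigma\xi-h$. Since $F$ is $\sigma$-invariant, $F(\xi'+h)-F(\xi')=-\Delta$. Hence
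$$2\Delta=\int_0^1\big\langle J(\xi+th)-J(\xi'+th),\,h\big\rangle\,dt .\tag{D.1}$$

Fix $t$, and let $(Y,Z)$ be the coupling of Lemma 3.1 for $\xi+th$ and $\xi'+th$. Put $e^T=L_{k+1}^b$. On $B(0,e^T)$, the form $Y$ is a gradient, and it vanishes on $\mathcal I$.

The map $J$ is $2$-Lipschitz, so $\mathbb E(Y+Z)$ differs from $J(\xi)-\sigma J(\xi)$ by at most $4\|h\|$ in norm. Thus $(Y,Z)/(Cr^{20})$ satisfies (H1)–(H4) on this ball, with $q=0$.

Apply Lemma 4.2(1) with $S=\{0\}$, $\lambda=1/2$ and $\varepsilon=\varepsilon_0$. It bounds the mean energy of $Y$ in $B(0,4\rho)\setminus B(0,\rho)$ by $Cr^{40}T$, where $\rho=e^{0.9T}$. By Lemma 3.2, the same bound holds on all of $B(0,4\rho)$, up to a constant. Iterating that lemma gives
$$\mathbb E\|Y\|^2_{B(0,4r)}\le Cr^{40}\,T\,(r/\rho)^{2\gamma}.$$
By (D.1), $|\Delta|\le Cr^{40}\sqrt T\,(r/\rho)^\gamma$. Since $\gamma\alpha\ge100$, this tends to zero as $k\to\infty$. So $\iota$ changes the weight by a factor in $[1/2,2]$, except on a set of atoms whose probability tends to zero.

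*Conclusion.* Distinct extremal Gibbs states are mutually singular [11, Theorem 7.7]. Both laws are rotation invariant, so their gradient marginals are mutually singular as well. Given $\epsilon>0$, choose an event $Q$ that depends on finitely many phase differences and satisfies $\mathbb P(\theta^1\notin Q)<\epsilon$ and $\mathbb P(\theta^2\in Q)<\epsilon$.

For large $k$, the frozen values on $\mathcal I$ determine whether each copy lies in $Q$. Applying $\iota$ gives
$$\mathbb P(\Omega_k,\ \theta^1\in Q)\le2\,\mathbb P(\theta^2\in Q)+o(1).$$
Therefore $\limsup_k\mathbb P(\Omega_k)\le3\epsilon$. Since $\epsilon$ is arbitrary, the theorem follows. ∎
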